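\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{mathpazo}
\numberwithin{equation}{section}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[nameinlink,capitalize]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zm}[1]{\mathbb{Z}/#1\mathbb{Z}}
\newcommand{\Maj}{\mathrm{Maj}}
\newcommand{\Thr}{\mathrm{Thr}}
\newcommand{\MOD}{\mathrm{MOD}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\ind}[1]{\mathbf{1}[#1]}

\title{On the degree of Majority over $\Zm{m}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{titlepage}
\maketitle
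\thispagestyle{empty}

\begin{abstract}
A polynomial $P$ over $\Zm{m}$ \emph{weakly represents} a Boolean function $F$ if the value $P(x)$ determines $F(x)$ for every $x\in\{0,1\}^n$. We consider the least degree of such a polynomial when $m$ is fixed and $F$ is the Majority function or, more generally, the function $\Thr_{n,k}$ that tests whether at least $k$ input bits are $1$.

We obtain the following results.
\begin{itemize}
\item Majority has sublinear degree: It is weakly represented by a polynomial of degree $O(n^{5/6})$ modulo $80$, modulo $91$, and modulo every integer with two sufficiently large coprime prime-power divisors. With $t$ sufficiently large divisors of this kind, the degree drops to
$$O\big(n^{2/3+1/(3t)}\big).$$
To our knowledge, no bound of the form $o(n)$ was previously known for any fixed modulus.

\item Symmetric polynomials cannot achieve this: If $m$ has $t$ distinct prime factors and $k\le n/2+1$, then the least degree of a symmetric polynomial weakly representing $\Thr_{n,k}$ is $n^{1/t+o(1)}k^{1-1/t}$, and for Majority it is $\Theta(n)$. The upper bound is unconditional. Bhatnagar, Gopalan and Lipton~[\emph{J.\ Comput.\ Syst.\ Sci.}, 72(2):252--285, 2006] obtained the case $t=2$, and the case of constant $k$, from the $abc$ conjecture.
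\end{itemize}

Thus asymmetry saves a polynomial factor in the degree of a symmetric function. It also follows that Majority has \emph{depth-two} circuits of generalized $\MOD_m$ gates of size $\exp(n^{1-\Omega(1)})$.
\end{abstract}
\end{titlepage}

\section{Introduction}

Low-degree polynomials are well understood modulo a prime, and poorly understood modulo an integer with two different prime factors. This gap is one of the main obstacles to proving lower bounds for circuits with modular counting gates.

Part of the explanation is that composite moduli are surprisingly powerful. Barrington, Beigel and Rudich~\cite{BBR94} showed that if $m$ has $t$ distinct prime factors, then the OR of $n$ bits is represented modulo $m$ by a polynomial of degree $O(n^{1/t})$. Modulo a prime power, linear degree is necessary. Their polynomial underlies Grolmusz's set systems and Ramsey graphs~\cite{Gro00} and Efremenko's locally decodable codes~\cite{Efr12}.

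There are two standard notions of representation. Let $F:\{0,1\}^n\to\{0,1\}$ and $P\in\Zm{m}[x_1,\ldots,x_n]$. We say that $P$ \emph{strongly represents} $F$ if $P(x)=0$ holds exactly when $F(x)=0$. We say that $P$ \emph{weakly represents} $F$ if $P(x)\neq P(y)$ whenever $F(x)\ne F(y)$. Equivalently, there is a set of residues $R$ such that $F(x)=1$ if and only if $P(x)\in R$. (This is also called a \emph{generalized} representation.) We write $\Delta_m(F)$ for the least degree of a weak representation. We write $\Delta^{\sym}_m(F)$ and $\delta^{\sym}_m(F)$ for the least degrees of a weak and of a strong representation by a \emph{symmetric} polynomial. Clearly,
$$\Delta_m(F)\le \Delta^{\sym}_m(F)\le \delta^{\sym}_m(F).$$

The Majority function $\Maj_n$ is a natural candidate for a function on which composite moduli give no advantage. Every strong representation of it has degree $\Omega(n)$~\cite{Tsa96}. So does every weak representation modulo a fixed prime power. Bhatnagar, Gopalan and Lipton~\cite{BGL06} related symmetric polynomials to simultaneous communication protocols, and deduced that $\Delta_m^{\sym}(\Maj_n)=\Omega(n)$ when $m$ is a product of two primes. For arbitrary polynomials, however, the known lower bounds on $\Delta_m(\Maj_n)$ are at most logarithmic (see Tardos and Barrington~\cite{TB98}). We know of no earlier upper bound better than $O(n)$ for any fixed $m$.

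Behind this gap lies a question that goes back to~\cite{BBR94,BGL06}: how much can asymmetry help in representing a symmetric function? The polynomial of~\cite{BBR94} is symmetric. So are the representations of degree $O(n^{1/t})$ that Hansen~\cite{Han06} found for the $\MOD_\ell$ functions, for moduli with $t$ sufficiently large coprime prime-power divisors. Green, Kreymer and Viola~\cite{GKV17} showed that asymmetry does help in the different setting of correlation with Parity.

Even for symmetric polynomials, the degree of the threshold function $\Thr_{n,k}(x)=\ind{x_1+\cdots+x_n\ge k}$ has not been determined. Bhatnagar, Gopalan and Lipton~\cite{BGL04,BGL06} proved the lower bound $\Omega(n^{1/t}k^{1-1/t})$ for strong representations, and for weak ones when $t=2$. They proved a nearly matching upper bound when $t=2$ and $k$ is constant. Assuming the $abc$ conjecture, they also did so when only one of these two conditions holds.

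\subsection{Our results}

Throughout, $m$ is fixed and implicit constants may depend on it.

\begin{enumerate}
\item We show that Majority has sublinear weak degree. Suppose that $m$ is divisible by powers $Q_1,\ldots,Q_t$ of $t\geq 2$ distinct primes, where
\begin{equation}\label{eq:wide}
\frac{1}{\lfloor Q_1/2\rfloor}+\frac1{Q_2}+\cdots+\frac1{Q_t}<\frac13 .
\end{equation}
Then (\cref{thm:main})
$$\Delta_m(\Maj_n)=O\big(n^{2/3+1/(3t)}\big),$$
and the same bound holds for every $\Thr_{n,k}$. For example, the degree is $O(n^{5/6})$ for $m=16\cdot5$, $m=13\cdot 7$ and $m=27\cdot 4$. For each $\varepsilon>0$, it is $O(n^{2/3+\varepsilon})$ for all $m$ with enough distinct prime factors.

\item We determine the symmetric degree of threshold functions up to a factor $n^{o(1)}$, for every modulus. Let $m$ have exactly $t$ distinct prime factors.
\begin{enumerate}
\item[(a)] For $1\le k\le n/2+1$, we have $\Delta^{\sym}_m(\Thr_{n,k})=\Omega(n^{1/t}k^{1-1/t})$ (\cref{thm:symlb}). In particular, $\Delta_m^{\sym}(\Maj_n)=\Omega(n)$.
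\item[(b)] For $1\le k\le n$ and $\varepsilon>0$, we have $\delta^{\sym}_m(\Thr_{n,k})=O_\varepsilon(n^{1/t+\varepsilon}k^{1-1/t})$ (\cref{thm:symub}). The proof uses the $p$-adic Subspace Theorem and no unproved hypothesis.
\end{enumerate}
\end{enumerate}

The first result and part (a) of the second give a polynomial gap between symmetric and arbitrary polynomials representing Majority. The first result also gives depth-two modular circuits of subexponential size for Majority (\cref{cor:circuits}). Some moduli, including $m=6$, do not satisfy \eqref{eq:wide} for any $t\geq 2$, and we do not know whether $\Delta_6(\Maj_n)=o(n)$. We also do not know whether our exponents for arbitrary polynomials are optimal.

\subsection{Organisation}
\cref{sec:prelims} collects the facts about polynomials and samplers that we need. The polynomial for Majority is constructed in \cref{sec:main}. \cref{sec:sym} contains the two bounds for symmetric polynomials, and \cref{sec:circuits} contains the application to circuits.

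\section{Preliminaries}\label{sec:prelims}

We write $|x|$ for the number of ones in $x\in\{0,1\}^n$, and set $\Maj_n=\Thr_{n,\lfloor n/2\rfloor+1}$. For a real number $\theta$, the fractional part is $\{\theta\}$ and the distance to the nearest integer is $\|\theta\|$. The residue $u\bmod a$ is taken in $\{0,\ldots,a-1\}$.

Every function from $\{0,1\}^n$ to a commutative ring is given by a unique multilinear polynomial, and its \emph{degree} is the degree of that polynomial. By M\"obius inversion, the coefficients are integer combinations of the values. In particular, an integer-valued function has the same degree over $\Z$ as over $\Q$.

\subsection{Periodic functions and polynomials over $\Zm{p^e}$}

The three lemmas below are standard (see, e.g.,~\cite{BBR94,BGL06,Han06}). We include their short proofs.

\begin{lemma}\label{lem:periodic}
Let $p$ be a prime, let $e\ge1$, and let $a,b$ be powers of $p$. Suppose that $\varphi:\Z^2\to\Zm{p^e}$ has period $a$ in its first argument and period $b$ in its second. If $s:\{0,1\}^n\to\Z_{\ge0}$ has degree at most $r$, then the function $x\mapsto\varphi(s(x),|x|)$ has degree at most $e(ar+b)$ over $\Zm{p^e}$.
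\end{lemma}
\begin{proof}
Let $E$ be the operator that shifts the first argument by $1$. We have $(E-1)^a=E^a-1+p\,U(E)$ for some polynomial $U$ with integer coefficients. On functions of period $a$, the operator $(E-1)^a$ therefore acts as $p\,U(E)$, and hence $(E-1)^{ea}\varphi=0$. The same reasoning applies to the second argument. Newton's forward difference formula now gives $c_{j,l}\in\Zm{p^e}$ such that
$$\varphi(u,w)=\sum_{j<ea}\ \sum_{l<eb}c_{j,l}\binom uj\binom wl\qquad\text{for all } u,w\ge0 .$$
The function $\binom{s(x)}{j}\binom{|x|}{l}$ is integer-valued and has degree at most $jr+l$ over $\Q$, hence also over $\Z$.
\end{proof}

A symmetric polynomial $P$ of degree at most $d$ over $\Zm m$ has the form $P(x)=\widetilde P(|x|)$, where $\widetilde P(w)=\sum_{j\le d}c_j\binom wj$. This formula defines $\widetilde P(w)$ for all integers $w\ge0$.

\begin{lemma}\label{lem:symperiod}
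Let $P$ be as above with $d\geq 1$, let $p^e$ divide $m$, and let $q\ge p^ed$ be a power of $p$. Then $\widetilde P(w+q)\equiv\widetilde P(w)\pmod{p^e}$ for all $w\ge0$.
\end{lemma}
\begin{proof}
For $1\le i\le d$, the number $\binom qi=\frac qi\binom{q-1}{i-1}$ is divisible by $p^e$. Now use the identity $\binom{w+q}{j}=\sum_i\binom qi\binom w{j-i}$.
\end{proof}

\begin{lemma}\label{lem:crt}
Let $Q_1,\ldots,Q_t$ be pairwise coprime divisors of $m$, and let $P_i$ be a polynomial of degree at most $d$ over $\Zm{Q_i}$. Then $P=\sum_i (m/Q_i)P_i$ is a polynomial of degree at most $d$ over $\Zm m$ with the following properties.
\begin{enumerate}
\item $P(x)=P(y)$ if and only if $P_i(x)=P_i(y)$ for all $i$.
\item $P(x)=0$ if and only if $P_i(x)=0$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Multiplication by $m/Q_i$ identifies $\Zm{Q_i}$ with the subgroup of $\Zm m$ of order $Q_i$. Subgroups of pairwise coprime orders form a direct sum.
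\end{proof}

\subsection{Samplers}

We need a family of small samples of the coordinates such that, for \emph{every} input, most samples estimate its weight well. Such a family is known as an averaging sampler (see, e.g.,~\cite{Gol11}). For $S=(i_1,\ldots,i_r)\in[n]^r$, put
$$w_S(x)=\frac nr\,(x_{i_1}+\cdots+x_{i_r}).$$

\begin{lemma}\label{lem:sampler}
Let $0<\eta<1$ and $\gamma>0$. Set $M=\lceil (n+1)/\eta\rceil$ and $r=\lceil 2/(\eta\gamma^2)\rceil$. There exist $S_1,\ldots,S_M\in[n]^r$ such that, for every $x\in\{0,1\}^n$, at most $\eta M$ indices $j$ satisfy $\big|w_{S_j}(x)-|x|\big|\ge\gamma n$.
\end{lemma}

The routine proof is in \cref{sec:sampler}.

\section{A polynomial of sublinear degree for Majority}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $t\ge2$, and let $m$ be divisible by powers $Q_1,\ldots,Q_t$ of $t$ distinct primes that satisfy \eqref{eq:wide}. Then, for all $1\le k\le n$,
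$$\Delta_m(\Thr_{n,k})=O\big(n^{2/3+1/(3t)}\big).$$
\end{theorem}

Condition \eqref{eq:wide} holds whenever every $Q_i$ is at least $3t+5$, since its left side is then at most $(t+1)/(3t+4)$. So, for each $t$, the theorem applies to all $m$ with sufficiently many distinct prime factors. For $t=2$, six prime factors are enough, because $\frac16+\frac1{11}<\frac13$.

The construction has three steps. First, one bit that depends only on $|x|$ modulo a prime power $A$ reduces the exact comparison of $|x|$ with $k$ to a comparison with a gap of $A/2$. Second, we amplify this gap. We replace $|x|$ by a count $s(x)$ of the votes cast by $O(n)$ small samples. This count has degree $O(n^2/A^2)$, its range is only $O(n)$, and its gap is a constant fraction of its range. This is the only asymmetric step. Third, a gap of this size can be detected from a constant amount of information about each of $t$ residues of $s(x)$, with moduli of size $O(n^{1/t})$.

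Combining a sampled estimate of the weight with an exact computation in a window is the idea behind the probabilistic polynomials of Alman and Williams~\cite{AW15}. Approximating a number by a sum of fractions determined by its residues is a familiar device in Chinese remaindering~\cite{HAB02}, and Hansen~\cite{Han06} used coarse information about residues to construct weak representations. Here the two ideas together give a single polynomial that is correct on all inputs. A few samples may be wrong, but all $t$ components of the polynomial work with exactly the same integer $s(x)$, so their residues remain consistent.

\subsection{Amplifying the gap}

Fix $k$ and a positive integer $A$. Define $\beta:\Z\to\{0,1\}$ by
$$\beta(w)=\begin{cases}1&\text{if }(w-k)\bmod A<A/2,\\ 0&\text{otherwise.}\end{cases}$$
This function has period $A$.

\begin{lemma}\label{lem:gap}
Let $0<\eta<1/3$, and set $M=\lceil (n+1)/\eta\rceil$ and $r=\lceil 32n^2/(\eta A^2)\rceil$. There is a function $s:\{0,1\}^n\to\{0,1,\ldots,2M\}$ of degree at most $r$ such that
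$$s(y)-s(x)\ge(1-3\eta)M\qquad\text{whenever}\quad |x|<k\le|y|\ \text{ and }\ \beta(|x|)=\beta(|y|).$$
\end{lemma}
\begin{proof}
Take $S_1,\ldots,S_M$ from \cref{lem:sampler} with $\gamma=A/(4n)$. Define
$$v_j(x)=\ind{w_{S_j}(x)\ge k-A/4}+\ind{w_{S_j}(x)\ge k+A/4},\qquad s(x)=\sum_{j=1}^M v_j(x).$$
Each $v_j$ takes values in $\{0,1,2\}$ and depends on at most $r$ variables. Hence $s$ has degree at most $r$.

Fix an input $z$, and call $j$ \emph{accurate} if $\big|w_{S_j}(z)-|z|\big|<A/4$. All but at most $\eta M$ indices are accurate. In each line below, the middle statement holds for every accurate $j$, and the last statement follows by summing over all $j$.
\begin{alignat}{4}
|z|&\le k-A/2 &\quad&\Longrightarrow\quad v_j(z)=0 &\quad&\Longrightarrow\quad s(z)\le 2\eta M,\label{eq:a}\\
|z|&< k &&\Longrightarrow\quad v_j(z)\le1 &&\Longrightarrow\quad s(z)\le (1+\eta) M,\label{eq:b}\\
|z|&\ge k &&\Longrightarrow\quad v_j(z)\ge1 &&\Longrightarrow\quad s(z)\ge (1-\eta) M,\label{eq:c}\\
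|z|&\ge k+A/2 &&\Longrightarrow\quad v_j(z)=2 &&\Longrightarrow\quad s(z)\ge (2-2\eta) M.\label{eq:d}
\end{alignat}
Now suppose that $|x|<k\le|y|$. There are two cases.
\begin{itemize}
\item Case $\beta(|x|)=\beta(|y|)=1$: The integer $|x|-k$ is negative, and its residue modulo $A$ is less than $A/2$. So $|x|-k<-A/2$. Apply \eqref{eq:a} to $x$ and \eqref{eq:c} to $y$.
\item Case $\beta(|x|)=\beta(|y|)=0$: The integer $|y|-k$ is non-negative, and its residue modulo $A$ is at least $A/2$. So $|y|-k\ge A/2$. Apply \eqref{eq:b} to $x$ and \eqref{eq:d} to $y$.
\end{itemize}
In both cases, $s(y)-s(x)\ge(1-3\eta)M$.
\end{proof}

\subsection{Detecting the gap from residues}

\begin{lemma}\label{lem:read}
Let $M,\alpha_1,\ldots,\alpha_t$ be positive integers, let $\eta>0$, and let $a_1,\ldots,a_t$ be pairwise coprime positive integers with $a_1\cdots a_t\ge M/\eta$. There are functions $\chi_i:\Z\to\{0,\ldots,\alpha_i-1\}$, where $\chi_i$ has period $a_i$, with the following property. If $|u-v|\le 2M$ and $\chi_i(u)=\chi_i(v)$ for all $i$, then
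$$\left\|\frac{v-u}{3M}\right\|<\eta+\sum_{i=1}^t\frac1{\alpha_i}.$$
\end{lemma}
\begin{proof}
Put $N=a_1\cdots a_t$, and let $c$ be an integer nearest to $N/(3M)$. The numbers $N/a_1,\ldots,N/a_t$ have no common factor, so there are integers $c_i$ with $c/N=\sum_i c_i/a_i$. Define
$$\chi_i(u)=\big\lfloor\alpha_i\{c_iu/a_i\}\big\rfloor .$$
This function has the required period and range. If $\chi_i(u)=\chi_i(v)$, then $\|c_i(v-u)/a_i\|<1/\alpha_i$. If this holds for all $i$, the triangle inequality gives $\|c(v-u)/N\|<\sum_i1/\alpha_i$. Finally,
$$\left|\frac{c(v-u)}N-\frac{v-u}{3M}\right|\le\frac{2M}{2N}\le\eta,$$
and the lemma follows.
\end{proof}

\subsection{Proof of \cref{thm:main}}

Write $Q_i=p_i^{e_i}$. Set $\alpha_1=\lfloor Q_1/2\rfloor$, and $\alpha_i=Q_i$ for $i\ge2$. By \eqref{eq:wide}, the number $\kappa=\sum_i1/\alpha_i$ is less than $1/3$. Put $\eta=\frac12(\frac13-\kappa)$, a positive constant.

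Let $A$ be the least power of $p_1$ that is at least $n^{(2t+1)/(3t)}$. Let $M$, $r$ and $s$ be given by \cref{lem:gap}. Let $a_i$ be the least power of $p_i$ that is at least $(M/\eta)^{1/t}$, and let $\chi_1,\ldots,\chi_t$ be given by \cref{lem:read}. Then
\begin{equation}\label{eq:sizes}
A=O\big(n^{(2t+1)/(3t)}\big),\qquad r=O\big(n^{(2t-2)/(3t)}\big),\qquad a_i=O\big(n^{1/t}\big).
\end{equation}
Define $P_i:\{0,1\}^n\to\Zm{Q_i}$ by
$$P_1(x)=2\chi_1(s(x))+\beta(|x|),\qquad\qquad P_i(x)=\chi_i(s(x))\quad(2\le i\le t).$$
By \cref{lem:periodic}, the degree of $P_1$ is at most $e_1(a_1r+A)$, and that of $P_i$ is at most $e_i(a_ir+1)$ for $i\geq 2$. By \eqref{eq:sizes}, all of these are $O(n^{(2t+1)/(3t)})$. Let $P$ be the polynomial over $\Zm m$ obtained from $P_1,\ldots,P_t$ by \cref{lem:crt}.

We claim that $P$ weakly represents $\Thr_{n,k}$. Suppose, to the contrary, that $|x|<k\le|y|$ and $P(x)=P(y)$. Then $P_i(x)=P_i(y)$ for all $i$. The integer expression defining $P_i$ lies in $\{0,\ldots,Q_i-1\}$, so these are equalities of integers. Hence
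$$\beta(|x|)=\beta(|y|)\qquad\text{and}\qquad \chi_i(s(x))=\chi_i(s(y))\quad\text{for all } i.$$
Put $\theta=(s(y)-s(x))/(3M)$. By \cref{lem:gap}, we have $\frac13-\eta\le\theta\le\frac23$, and so $\|\theta\|\ge\frac13-\eta$. By \cref{lem:read}, we have $\|\theta\|<\eta+\kappa=\frac13-\eta$. This contradiction proves the theorem.\qed

\section{Tight bounds for symmetric polynomials}\label{sec:sym}

In this section, $m=p_1^{e_1}\cdots p_t^{e_t}$ is the prime factorisation of an arbitrary integer $m\ge2$.

\subsection{A lower bound for weak representations}

\begin{theorem}\label{thm:symlb}
For $1\le k\le n/2+1$, we have $\Delta_m^{\sym}(\Thr_{n,k})=\Omega\big(n^{1/t}k^{1-1/t}\big)$.
\end{theorem}

Complementing all variables shows that $\Thr_{n,k}$ and $\Thr_{n,n-k+1}$ have the same weak symmetric degree, so the theorem also handles larger $k$.

The proof begins with the pigeonhole argument that Bhatnagar, Gopalan and Lipton~\cite{BGL04,BGL06} used for strong representations. To deal with an arbitrary accepting set and any number of primes, we add a Ramsey-theoretic step in the manner of Chandra, Furst and Lipton~\cite{CFL83}. It uses the following case of Gallai's theorem (see~\cite[Chapter 2]{GRS90}). Let $\mathbf u_1,\ldots,\mathbf u_t$ be the standard basis of $\Z^t$.

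\begin{theorem}[Gallai]\label{thm:gallai}
For all $m$ and $t$ there is a positive integer $G$ such that every colouring of $\{0,\ldots,G\}^t$ with $m$ colours contains points $z,\ z+l\mathbf u_1,\ \ldots,\ z+l\mathbf u_t$ of the same colour, for some integer $l$ with $1\le l\le G$.
\end{theorem}

\begin{proof}[Proof of \cref{thm:symlb}]
Let $P$ be a symmetric polynomial of degree $d$ that weakly represents $\Thr_{n,k}$. Since $d\ge1$, we may assume that $n$ is large in terms of $m$. Let $G$ be as in \cref{thm:gallai}.

Fix an integer $h$ with $1\le h\le k$, to be chosen at the end, and put $D=\max(d,h)$. Let $q_i$ be the least power of $p_i$ that is at least $p_i^{e_i}D$. Then $h\le q_i\le m^2D$. By \cref{lem:symperiod}, $\widetilde P$ has period $q_i$ modulo $p_i^{e_i}$. Set
$$K=\left\lceil\frac h{tG}\right\rceil,\qquad B=\prod_{i=2}^t\left\lceil\frac{q_i}K\right\rceil,\qquad W=\left\lfloor\frac{n-k+1}G\right\rfloor .$$
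We claim that
\begin{equation}\label{eq:claim}
q_1B>W.
\end{equation}

Suppose not. For each $i\ge2$, divide $\{0,\ldots,q_i-1\}$ into $\lceil q_i/K\rceil$ intervals of at most $K$ integers each. Among the $B+1$ numbers $0,q_1,\ldots,Bq_1$, there are two whose residues modulo $q_i$ lie in the same interval for every $i\geq 2$. Their positive difference $w_0$ satisfies
$$q_1\le w_0\le W\qquad\text{and}\qquad w_0\equiv c_i \pmod{q_i}\quad(1\le i\le t),$$
for some integers $c_i$ with $|c_i|\le K-1$ (where $c_1=0$).

For $z\in\{0,\ldots,G\}^t$, let $j(z)=j_0+\sum_i c_iz_i$, where the integer $j_0$ is chosen so that the largest value of $j(z)$ is $k-1$. Since $tG(K-1)\le h-1$, all values of $j(z)$ lie in $[k-h,k-1]$. Give $z$ the colour $\widetilde P(j(z))\in\Zm m$. By \cref{thm:gallai}, there are $j\in[k-h,k-1]$ and $1\le l\le G$ such that $j+lc_i\ge0$ and
$$\widetilde P(j+lc_i)=\widetilde P(j)\qquad\text{for all } i.$$
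Put $w=j+lw_0$. For each $i$ we have $w\equiv j+lc_i\pmod{q_i}$, and hence $\widetilde P(w)\equiv\widetilde P(j)\pmod{p_i^{e_i}}$. Therefore $\widetilde P(w)=\widetilde P(j)$. But $0\le j<k$, whereas
$$k\le k-h+q_1\le w\le k-1+GW\le n .$$
So $P$ does not weakly represent $\Thr_{n,k}$. This contradiction proves \eqref{eq:claim}.

Since $K\le h\le q_i$, we have $\lceil q_i/K\rceil\le 2q_i/K\le 2tG\,m^2D/h$. Also $W\ge n/(4G)$, because $n-k+1\ge n/2$ and $n$ is large. Substituting these bounds in \eqref{eq:claim} gives
$$D^t\ge c\,n\,h^{t-1},$$
where $c\in(0,1]$ depends only on $m$. Now choose $h=\min(k,\lfloor cn/2\rfloor)$. For large $n$, this is a positive integer and $h\ge ck/4$. Moreover $h^t<cnh^{t-1}$, which forces $D=d$. Thus $d^t\ge cn(ck/4)^{t-1}$.
\end{proof}

Comparing \cref{thm:main,thm:symlb}, we get the following.

\begin{corollary}
Suppose that $m$ satisfies the hypothesis of \cref{thm:main} with $t=2$. Then $\Delta_m^{\sym}(\Maj_n)=\Omega(n)$, whereas $\Delta_m(\Maj_n)=O(n^{5/6})$.
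\end{corollary}

\subsection{An upper bound for strong representations}

\begin{theorem}\label{thm:symub}
For every $\varepsilon>0$ and all $1\le k\le n$, we have $\delta_m^{\sym}(\Thr_{n,k})=O_\varepsilon\big(n^{1/t+\varepsilon}k^{1-1/t}\big)$.
\end{theorem}

The polynomial is that of~\cite{BGL04,BGL06}: it checks that $|x|$ has a residue less than $k$ modulo a suitable power of each $p_i$. We show that its correctness follows from Schlickewei's form of the Subspace Theorem. Below, $|\cdot|_\infty$ is the usual absolute value, and $|\cdot|_p$ is the $p$-adic absolute value with $|p|_p=1/p$.

\begin{theorem}[Schlickewei~\cite{Sch77}; see also~\cite{Bil08}]\label{thm:subspace}
Let $r\ge2$ and $\varepsilon>0$, and let $\Sigma$ consist of $\infty$ and finitely many primes. For each $v\in\Sigma$, let $L_{v,1},\ldots,L_{v,r}$ be linearly independent linear forms in $r$ variables with rational coefficients. Then the non-zero $z\in\Z^r$ with
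$$\prod_{v\in\Sigma}\prod_{j=1}^r|L_{v,j}(z)|_v\le\big(\max_j|z_j|\big)^{-\varepsilon}$$
lie in finitely many proper subspaces of $\Q^r$.
\end{theorem}

\begin{lemma}\label{lem:close}
For every $\varepsilon>0$ there is a constant $C\ge1$, depending only on $\varepsilon$ and $p_1,\ldots,p_t$, such that all non-zero integers $y_1,\ldots,y_t$ satisfy
\begin{equation}\label{eq:close}
\prod_{i=1}^t|y_i|_{p_i}^{-1}\le C\,H^{1+\varepsilon}K^{t-1},\qquad\text{where } H=\max_i|y_i|,\quad K=1+\max_{i,j}|y_i-y_j| .
\end{equation}
\end{lemma}
\begin{proof}
We show that for each subspace $V\subseteq\Q^t$, the inequality \eqref{eq:close} holds for all $y\in V$ with non-zero integer coordinates, with a constant depending on $V$. The proof is by induction on $r=\dim V$. The case $r=0$ is vacuous. Let $\mathbf 1=(1,\ldots,1)$.

Suppose first that $\mathbf 1\notin V$. Then $\max_{i,j}|y_i-y_j|$ is a norm on the real span of $V$, so $H=O(K)$. The left side of \eqref{eq:close} is at most $H^t=O(HK^{t-1})$.

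If $V=\Q\mathbf 1$, then all $y_i$ are equal. Since the primes are distinct, the left side of \eqref{eq:close} is at most $H$.

Suppose finally that $\mathbf 1\in V$ and $r\ge2$. The forms $y_i-y_1$ span the dual of $V/\Q\mathbf 1$. Choose $r-1$ of them, $D_2,\ldots,D_r$, that are linearly independent on $V$. They vanish at $\mathbf 1$ and $y_i$ does not, so $y_i,D_2,\ldots,D_r$ are linearly independent on $V$ for each $i$. Identify $V\cap\Z^t$ with $\Z^r$ by choosing a basis; the coordinates of $y$ are then $O(H)$. Apply \cref{thm:subspace} with $\Sigma=\{\infty,p_1,\ldots,p_t\}$, using the forms $y_1,D_2,\ldots,D_r$ at $\infty$ and the forms $y_i,D_2,\ldots,D_r$ at $p_i$. Each $D_j(y)$ is an integer of absolute value less than $K$. So the double product in \cref{thm:subspace} is at most
$$HK^{r-1}\prod_i|y_i|_{p_i}.$$
Outside finitely many proper subspaces of $V$, this quantity is therefore $\Omega(H^{-\varepsilon})$, which gives \eqref{eq:close} because $r\le t$. On each of the exceptional subspaces, \eqref{eq:close} holds by induction.
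\end{proof}

\begin{proof}[Proof of \cref{thm:symub}]
Let $C$ be given by \cref{lem:close}, and let $q_i$ be the least power of $p_i$ that exceeds $(Cn^{1+\varepsilon}k^{t-1})^{1/t}$. Define $P_i:\{0,1\}^n\to\Zm{p_i}$ by
$$P_i(x)=\ind{\,|x|\bmod q_i\ge k\,}.$$
This function is symmetric, and it has degree $O(q_i)$ by \cref{lem:periodic} (with $s=0$). By \cref{lem:crt}, it suffices to show that all the $P_i(x)$ vanish if and only if $|x|<k$.

If $|x|<k$, they clearly all vanish. Suppose that they all vanish and $|x|\ge k$. Then the integers $y_i=|x|-(|x|\bmod q_i)$ lie in $[1,n]$, and any two of them differ by at most $k-1$. Since $q_i$ divides $y_i$, \cref{lem:close} gives $q_1\cdots q_t\le Cn^{1+\varepsilon}k^{t-1}$. This contradicts the choice of the $q_i$.
\end{proof}

\begin{remark}
The constant in \cref{thm:symub} is ineffective, because \cref{thm:subspace} is. The constants in \cref{thm:main,thm:symlb} are effective, and those two theorems do not use the Subspace Theorem.
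\end{remark}

\section{Connection to modular circuits}\label{sec:circuits}

\begin{definition}
A \emph{generalized $\MOD_m$ gate} is specified by a set $R\subseteq\Zm m$. It outputs $1$ if the sum of its Boolean inputs modulo $m$ lies in $R$, and $0$ otherwise. An input may be fed to a gate several times.
\end{definition}

Depth-two circuits of such gates need exponential size for AND, and hence for Majority, if the modulus of the output gate is a fixed prime power~\cite{BST90}. For composite moduli, the polynomial of~\cite{BBR94} gives depth-two circuits of subexponential size for AND (see~\cite{IKK22}). Chapman and Williams~\cite{CW22} showed that, for every $\varepsilon>0$ and a suitable modulus, all symmetric functions have circuits of size $\exp(O(n^\varepsilon))$ and depth \emph{three}. For Majority, \cref{thm:main} gives subexponential size already in depth two.

\begin{corollary}\label{cor:circuits}
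Under the hypothesis of \cref{thm:main}, $\Maj_n$ is computed by a depth-two circuit of generalized $\MOD_m$ gates of size $\exp\big(O(n^{2/3+1/(3t)}\log n)\big)$.
\end{corollary}
\begin{proof}
We use the standard simulation of monomials by gates of a coprime modulus. Let $P=\sum_i(m/Q_i)P_i$ be the polynomial of degree $d=O(n^{2/3+1/(3t)})$ constructed in \cref{sec:main}.

Fix $i$, and choose a prime $p$ that divides $m$ but not $Q_i$. For $T\subseteq[n]$ and $y\in(\Zm p)^T$, let $\ell_y(x)=\sum_{j\in T}y_j(1-x_j)\in\Zm p$. Then
$$\sum_{y}\Big(\ind{\ell_y(x)=0}-\ind{\ell_y(x)=1}\Big)=p^{|T|}\prod_{j\in T}x_j .$$
Indeed, if $x_j=1$ for all $j\in T$, then every $\ell_y(x)$ is $0$. Otherwise, $\ell_y(x)$ takes each value for equally many $y$.

Each indicator on the left is a generalized $\MOD_m$ gate applied to the variables, and $p$ is invertible modulo $Q_i$. So $P_i$ is a linear combination, over $\Zm{Q_i}$, of at most $2p^d(n+1)^d$ such gates. Consequently $P$ is a linear combination of $\exp(O(d\log n))$ gates over $\Zm m$. One more gate checks whether this combination lies in $\{P(x):\Maj_n(x)=1\}$.
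\end{proof}

\appendix

\section{Proof of \cref{lem:sampler}}\label{sec:sampler}

\begin{proof}
Choose $S_1,\ldots,S_M$ independently and uniformly from $[n]^r$, and fix $x\in\{0,1\}^n$. The random variable $w_{S_j}(x)/n$ has mean $|x|/n$ and variance at most $1/(4r)$. By Chebyshev's inequality, it deviates from its mean by $\gamma$ or more with probability at most $1/(4r\gamma^2)\le\eta/8$.

Let $\ell=\lceil\eta M\rceil$, so that $n+1\le\ell\le M$. The probability that at least $\ell$ of the samples deviate in this way is at most
$$\binom M\ell\Big(\frac\eta8\Big)^{\ell}\le\Big(\frac{3M}{\ell}\cdot\frac\eta8\Big)^{\ell}\le2^{-\ell}\le2^{-n-1}.$$
By a union bound over the $2^n$ inputs, there is a choice of $S_1,\ldots,S_M$ for which every input has at most $\ell-1<\eta M$ deviating samples.
\end{proof}

\end{document}
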